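\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathbb L}
\newcommand{\gS}{\mathfrak S}
\newcommand{\ts}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rank}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title[Coherent systems in genus at most five]{Coherent systems on curves of genus at most five and higher rank Brill--Noether theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
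We compute the motives of the moduli spaces of coherent systems on a curve of genus $2\le g\le5$ and Clifford index at least $g-3$, for any rank and number of sections and in every stability chamber. Apart from one ray of numerical types, these spaces are empty or smooth and irreducible of the expected dimension. For non-hyperelliptic curves of genus four and for curves of genus five and Clifford index two, we determine exactly which higher rank Brill--Noether loci are non-empty.
\end{abstract}

\maketitle

\section*{Introduction}

Let $C$ be a smooth projective complex curve of genus $g\ge2$, with canonical bundle $K$. The {\it Brill--Noether locus} $B(r,d,k)$ parametrizes stable bundles of rank $r$ and degree $d$ with at least $k$ independent sections. Its expected dimension is
\[\beta(r,d,k)=r^2(g-1)+1-k\bigl(k-d+r(g-1)\bigr).\]
A {\it coherent system} of type $(r,d,k)$ is a bundle $E$ of rank $r$ and degree $d$ together with a $k$-dimensional subspace $V\subset H^0(E)$. Stability of coherent systems depends on a real parameter $\alpha$, and gives moduli spaces $G(\alpha;r,d,k)$ of the same expected dimension \cite{KN,BGMN}. The higher rank Brill--Noether problem asks when these spaces are non-empty, and what their dimensions, singularities, components and cohomology are; see \cite{Ne} for a survey. The following is known in arbitrary rank.
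\begin{itemize}
\item For $d\le2r$, non-emptiness of $B(r,d,k)$ was decided by Brambila-Paz, Grzegorczyk and Newstead \cite{BGN} and by Mercat \cite{Me1,Me2}; coherent systems in this range are treated in \cite{BGMMN2}. By Serre duality this covers the Brill--Noether loci for $g\le3$.
\item For larger slopes there are the existence results of \cite{Te,BMNO} and the Clifford bounds of \cite{Re,Me3}. Lange and Newstead \cite{LN4,LN5} improved both in genus four and five, but a gap between the examples and the bounds remained.
\item For $k=1$, the motives of the spaces $G(\alpha;r,d,k)$ were computed by Mozgovoy and Reineke \cite{MR}, following Thaddeus \cite{Th} in rank two.
\end{itemize}

In this paper we close the gap in genus four and five, and compute the motives for all $k$ when $g\le5$. We use two operations. One is Serre duality. The other is the {\it dual span} \cite{PR,Bu}, which replaces $E$ by the dual of the kernel of $V\ts\OO\to E$, and which Mercat used for slopes at most $2$. For $g\le5$, alternating the two operations almost always lowers the rank. This gives a descent proof of the Petri property in all ranks. It also gives a functional equation for the generating series of motives. As for framed quiver moduli \cite{ER,MMNS}, the series that enters is the framed series divided by the unframed one. Our existence proof follows the pattern of Dr\'ezet and Le Potier \cite{DLP}, with a sequence of rigid bundles on $C$ in place of the exceptional bundles on the plane. For a derived category approach to genus four, which we do not use, see \cite{Vi}.

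\subsection*{Main results}
Throughout the paper $2\le g\le5$, the curve $C$ is not hyperelliptic if $g=4$, and it is neither hyperelliptic nor trigonal if $g=5$. Put $\delta=(1,g-1,2)$. Let $G(0;r,d,k)$ be the moduli space of coherent systems whose underlying bundle is stable.

\begin{mainthm}\label{main1}
Let $v=(r,d,k)$ be a type which is not a multiple of $\delta$.
\begin{enumerate}
\item For every $\alpha\ge0$, the space $G(\alpha;v)$ is empty or smooth and irreducible of dimension $\beta(v)$.
\item If $\gcd(r,d,k)=1$ and $\alpha>0$ is not a critical value, the motive of the projective variety $G(\alpha;v)$ is computed from the zeta function of $C$ by the finite recursion of Section~\ref{sec:rec}. It is a polynomial in the classes $[\Sym^iC]$, whose coefficients are rational functions of $\LL$ depending only on $g$, $\alpha$ and $v$.
\end{enumerate}
\end{mainthm}

For the Brill--Noether loci it is enough, by Serre duality, to consider $k\ge1$ and $0<d\le r(g-1)$; the only stable bundle of degree at most $0$ with a section is $\OO$. In this range put $\mu=d/r$, and define a bound $b(r,d)$ and two sets of types $\mathcal E$, $\mathcal W$ as follows. For $g=4$, put
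\[
b(r,d)=\begin{cases}(d+3r)/4&0<\mu\le2,\\ 3(d+r)/7&2<\mu<3,\\ 3r/2&\mu=3,\end{cases}
\qquad
\begin{aligned}\mathcal E&=\{(3,6,4),(1,3,2)\},\\ \mathcal W&=\{(1,1,1),(2,5,3)\}.\end{aligned}
\]
For $g=5$, put
\[
b(r,d)=\begin{cases}\dfrac{j^2d+4jr}{2j^2+2j+1}&4-\dfrac4j<\mu\le4-\dfrac4{j+1},\quad j=1,2,\dots,\\[2mm] 2r-1&\mu=4,\end{cases}
\]
\begin{align*}
\mathcal E&=\{(j^2,4j(j-1),2j^2-2j+1)\mid j\ge2\}\cup\{(1,4,2),(2,8,4)\},\\
\mathcal W&=\{(j(j+1)/2,2j^2-1,j^2)\mid j\ge1\}.
\end{align*}

\begin{mainthm}\label{main2}
Let $g\in\{4,5\}$ and $v=(r,d,k)$ with $k\ge1$ and $0<d\le r(g-1)$. Then $B(r,d,k)$ is non-empty if and only if either $v\in\mathcal E$, or $k\le b(r,d)$ and $v$ is not of the form $mw$ with $w\in\mathcal W$ and $m\ge2$.

If $B(r,d,k)$ is non-empty and $v$ is not a multiple of $\delta$, then it is irreducible of dimension $\beta(v)$, and its singular locus is $B(r,d,k+1)$.
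\end{mainthm}

Theorem~\ref{main1} does not extend to genus six: Mukai's bundle on a general curve of that genus is a point of $B(2,10,5)$, and $\beta(2,10,5)=-4$.

\section{Preliminaries}

\subsection{Coherent systems}
Put $c=g-1$. A {\it system} $X=(E,V)$ is a coherent sheaf $E$ with a subspace $V\subset H^0(E)$. It is {\it complete} if $V=H^0(E)$. Its type is $v=(r,d,k)=(\rank E,\deg E,\dim V)$. We write
\[l=k-d+cr,\qquad \mu=d/r,\qquad \kappa=k/r,\qquad \lambda=l/r,\]
so that $\mu=\kappa-\lambda+c$, and $l=h^1(E)$ for a complete system. Decorations on a type carry over to these symbols. A filtration $(E_i)$ of $E$ induces the filtration $(E_i,V\cap H^0(E_i))$ of $X$, whose factors are again systems.

For $\alpha>0$, a system with $E$ locally free is {\it $\alpha$-(semi)stable} if the slope $\mu_\alpha=\mu+\alpha\kappa$ of every proper nonzero subsystem is less than (or equal to) $\mu_\alpha(X)$. For a fixed type this notion changes only at finitely many critical values of $\alpha$, and the $\alpha$-semistable systems have a projective moduli space, constructed as a GIT quotient \cite{KN,BGMN}. We call $X$ {\it $0$-(semi)stable} if $E$ is a (semi)stable bundle. Let $\gS_\alpha(v)$ be the stack of $\alpha$-semistable systems of type $v$, and put $\gS(v)=\gS_0(v)$.

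\subsection{Extensions and deformations}
Systems form an extension closed subcategory of the abelian category of all maps $V\ts\OO\to E$. By \cite{He,BGMN}, the groups $\Ext^i$ in this category vanish for $i>2$, the Euler form is
\begin{equation}\label{eq:chi}
\chi(v,v')=kl'+rd'-r'd-crr'=rr'(\kappa\lambda'-c-\mu+\mu'),
\end{equation}
and
\begin{equation}\label{eq:ext2}
\Ext^2(X,X')=\Hom(E',N_X\ts K)^*,\qquad N_X=\ker(V\ts\OO\to E).
\end{equation}
In particular $\beta(v)=1-\chi(v,v)$, and
\begin{equation}\label{eq:delta}
\chi(v,\delta)=\chi(\delta,v)=2k-d.
\end{equation}
We use the following standard facts from deformation theory.
\begin{itemize}
\item[(D1)] The stack of systems of type $v$ has dimension at least $-\chi(v,v)$ at every point $X$. Its tangent space is $\Ext^1(X,X)$. If $\Ext^2(X,X)=0$, it is smooth of dimension $-\chi(v,v)$ at $X$.
\item[(D2)] Let $\mathfrak X'$, $\mathfrak X''$ be finite type stacks of systems of types $v'$, $v''$, such that $\Ext^2(X'',X')=0$ for all their points. Then the stack of exact sequences $0\to X'\to X\to X''\to0$ is a vector bundle stack of rank $-\chi(v'',v')$ over $\mathfrak X'\times\mathfrak X''$.
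\item[(D3)] Deformations of a surjection $X\to X''$ with fixed target are governed by $\RHom(X,X')$, where $X'$ is the kernel. If $\Ext^2(X,X')=0$, they form a smooth stack of dimension $-\chi(v,v')$.
\item[(D4)] Deformations of a map of bundles $f:A\to P$ with fixed target are governed by $\RHom(A,\Cone f)$. If $\Ext^1(A,\coker f)=0$, they form a smooth stack of dimension $\chi(A,P)-\chi(A,A)$.
\end{itemize}

\subsection{The Clifford bound}

\begin{defn}
A nonzero bundle $E$ is {\it extremal} if it is semistable of slope $c$ and $h^0(E)=2\rank E$. An extremal system is the complete system of an extremal bundle.
\end{defn}

\begin{lem}\label{lem:cliff}
If $E$ is a nonzero bundle with $\mu_{\max}(E)\le c$, then $h^0(E)\le2\rank E$, with equality only if $E$ is extremal.
\end{lem}
\begin{proof}
We may assume that $E$ is semistable with $0\le\mu\le c$. Then $h^0(E)\le r+d/2$ by Clifford's theorem for semistable bundles \cite{BGN}. This settles the cases $\mu<1$ and $g\le3$. For $g=4$ and $1\le\mu\le3$ we have $h^0(E)\le(d+r)/2$ by \cite{Re}. For $g=5$ and $1\le\mu\le4$ we have $h^0(E)\le r+(d-r)/3$ by \cite{Me3}.
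\end{proof}

\subsection{Kernel bundles}

\begin{lem}\label{lem:ker}
Let $X=(E,V)$ be a system with $E$ locally free and $N_X\ne0$. Let $B^*\subset N_X$ be a stable subbundle of slope $\mu_{\max}(N_X)$. Then $\deg B>0$, and $X$ has a subsystem $(I,V_1)$ such that $V_1^*$ is the image of $V^*\to H^0(B)$ and
\[0<\rank I\le\dim V_1-\rank B,\qquad \deg I\ge\deg B.\]
If moreover $\mu_{\max}(E)\le c$ and $\mu(B)\le c$, then $(I,V_1)$ is extremal and $\rank I\le\rank B$.
\end{lem}
\begin{proof}
The bundle $N_X$ is a subbundle of a trivial bundle and has no sections, so $\mu_{\max}(N_X)<0$. Let $V_1\subset V$ be the smallest subspace with $B^*\subset V_1\ts\OO$, and let $I$ be the image of $V_1\ts\OO$ in $E$. The kernel of $V_1\ts\OO\to I$ is an extension of a subsheaf of $N_X/B^*$ by $B^*$, and $\mu_{\max}(N_X/B^*)<0$. This gives the inequalities. Under the last hypothesis, Lemma~\ref{lem:cliff} gives $\dim V_1\le2\rank B$. Hence $\rank I\le\rank B$ and $2\rank I\le\dim V_1$. Now apply Lemma~\ref{lem:cliff} to $I$.
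\end{proof}

\section{Smoothness and irreducibility}

\subsection{The Petri map}

\begin{thm}\label{thm:petri}
If $E$ is a stable bundle which is not extremal, then the Petri map
\[H^0(E)\ts H^0(E^*\ts K)\to H^0(E\ts E^*\ts K)\]
is injective. In particular $h^0(E)h^1(E)\le cr^2+1$.
\end{thm}
\begin{proof}
By a {\it relation} we mean a triple $(A,B,\xi)$, where $A,B$ are stable bundles and $\xi\ne0$ lies in the kernel of $H^0(A)\ts H^0(B)\to H^0(A\ts B)$. Its size is the rank of the tensor $\xi$. Call it {\it bad} if $\mu(A)+\mu(B)\le2c$ and the two slopes are not both equal to $c$. We claim that there are no bad relations.

Suppose there is one, of minimal size $n$. It determines an $n$-dimensional space $W\subset H^0(A)$, an embedding $W^*\subset H^0(B)$ and a complex
\begin{equation}\label{eq:pair}
0\to B^*\to W\ts\OO\to A\to0.
\end{equation}
Let $N=\ker(W\ts\OO\to A)$. Replacing $B^*$ by a stable subbundle of $N$ of maximal slope does not increase $\mu(B)$ or the size. So we get another bad relation of size $n$, in which $W^*$ generates $B$. Doing the same on the other side, we may assume that $W$ generates $A$ as well. The ranks are now at most $n$, so only finitely many slopes occur. Choose such a relation with $\mu(A)+\mu(B)$ minimal. Then $B^*$ is a subbundle of $N$ of maximal slope. Therefore the middle cohomology $H=N/B^*$ of \eqref{eq:pair} has negative degree unless it vanishes. By symmetry the same holds for $H^*$. Thus \eqref{eq:pair} is exact.

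Let $a\le b$ be the ranks of $A$ and $B$, interchanging them if necessary, and let $d$ be their common degree. Then $h^0(A)\ge n=a+b$. If $\mu(A)\le c$, Lemma~\ref{lem:cliff} gives $a=b$ and $\mu(A)=\mu(B)=c$, which is excluded. So $\mu(A)>c>\mu(B)$ and $a<b$. We have
\[n(n-d+ca)-ca^2=(b-a)^2+(4-c)ab+\bigl(2cab-d(a+b)\bigr).\]
The three terms on the right are non-negative. Their sum is $1$ only if $c=4$, $b=a+1$ and $d(2a+1)=8a(a+1)$. This is impossible, because $2a+1$ is prime to $8a(a+1)$. Hence
\[h^0(A)h^1(A)\ge ca^2+2>h^0(A\ts A^*\ts K).\]
So there is a relation $(A,A^*\ts K,\xi')$. It is bad, and by Lemma~\ref{lem:cliff} its size is at most $h^0(A^*\ts K)\le2a<n$. This contradiction proves the claim.

Now suppose that the Petri map of $E$ is not injective. By the claim $\mu(E)=c$. For the complete system $X$ of $E$ there is a nonzero map $E\ts K^{-1}\to N_X$, so $\mu_{\max}(N_X)\ge-c$. By Lemma~\ref{lem:ker}, $E$ has an extremal subsheaf, which is equal to $E$ by stability.
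\end{proof}

\begin{lem}\label{lem:num}
The complete system of a stable bundle $E$ has the following properties.
\begin{enumerate}
\item $(\kappa-1)(\lambda-1)\le1$.
\item If $\kappa>1$, then $\kappa(2c-\mu)\le2c$, with equality only if $E$ is extremal.
\end{enumerate}
\end{lem}
\begin{proof}
For extremal bundles both are equalities. Let $E$ be non-extremal, so that $kl\le cr^2+1$. Part (1) says $kl\le r(k+l)$. If $kl\le4r^2$, this follows from $k+l\ge2\sqrt{kl}$. If $kl=4r^2+1$, it follows from $k+l\ge4r+1$. For (2), write
\[2cr^2-k(2cr-d)=(cr^2-kl)+(k-2r)^2+(4-c)r(k-r).\]
If $kl\le cr^2$, the sum is positive unless $k=l=2r$. If $kl=cr^2+1$, it is positive unless either $c=4$ and $|k-2r|\le1$, or $(c,r,k)=(3,1,2)$. In the first case $k$ divides $4r^2+1$ only if $k=1$, contrary to $k>r$. In the second case $E$ is extremal.
\end{proof}

\subsection{Vanishing of obstructions}

\begin{prop}\label{prop:ext2}
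\begin{enumerate}
\item If $X$ is $0$-semistable of slope $\mu\ne c$, then all nonzero subsheaves of $N_X$ have slope less than $\mu-2c$.
\item Let $\alpha\ge0$, and let $X,X'$ be $\alpha$-semistable with $\mu_\alpha(X)\le\mu_\alpha(X')$. Then $\Ext^2(X,X')=0$, unless $\mu_\alpha(X)=\mu_\alpha(X')=c+2\alpha$ and $X$ has a nonzero subsystem whose type is a multiple of $\delta$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume $N_X\ne0$. Take $B$ and $Y=(I,V_1)$ as in Lemma~\ref{lem:ker}, and put $\nu=\mu(B)$ and $\kappa_B=h^0(B)/\rank B>1$. By that lemma and Lemma~\ref{lem:num}(2),
\begin{equation}\label{eq:Y}
\mu(Y)\ge\frac{\nu}{\kappa_B-1}\ge2c-\nu,\qquad \kappa(Y)\ge\frac{\kappa_B}{\kappa_B-1},
\end{equation}
and $\mu(Y)=2c-\nu$ only if $B$ is extremal. This proves (1).

Suppose that $\Ext^2(X,X')\ne0$. Let $Q$ be a stable quotient of $E'$ of minimal slope, and let $Y'$ be the corresponding quotient system of $X'$. By \eqref{eq:ext2}, $\mu(Q)\le2c-\nu\le\mu(Y)$. Let $(\kappa_1,\lambda_1)$ and $(\kappa_2,\lambda_2)$ be the invariants of the complete systems of $Q$ and $B^*\ts K$, so that $\lambda_2=\kappa_B$. Since $\kappa_1-\lambda_1\le\kappa_2-\lambda_2$, we have $\kappa_1\le\kappa_2$ or $\lambda_2\le\lambda_1$. In either case Lemma~\ref{lem:num}(1) gives $(\kappa_1-1)(\kappa_B-1)\le1$, the case $\kappa_1\le1$ being trivial. By \eqref{eq:Y}, $\kappa(Y')\le\kappa_1\le\kappa(Y)$. Therefore
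\[\mu_\alpha(X')\le\mu_\alpha(Y')\le\mu_\alpha(Y)\le\mu_\alpha(X),\]
and equality holds throughout. So $B$ is extremal, $\mu(Y)=\mu(Y')=c$ and $\kappa(Y')\le2\le\kappa(Y)$. If $\alpha>0$, this gives $\kappa(Y)=2$. If $\alpha=0$, the same follows from Lemma~\ref{lem:cliff}.
\end{proof}

\subsection{Irreducibility}
We use the connectedness argument of Mukai, in the form given in \cite{KLS}, on a framed moduli space as in \cite{ER}.

Let $v$ be a type which is not a multiple of $\delta$, and let $\alpha>0$ be non-critical with $\mu_\alpha(v)\ne c+2\alpha$. Fix $p\in C$. Let $M$ be the moduli space of pairs $(X,s)$, where $X\in\gS_\alpha(v)$ and $s\in E_p^{\oplus2}$ does not come from a proper subsystem with the same $\alpha$-slope. Such pairs have no automorphisms. By the Hilbert--Mumford criterion, $M$ is the GIT quotient of the vector bundle over $\gS_\alpha(v)$ with fibre $E_p^{\oplus2}$, taken relative to the moduli space of $\gS_\alpha(v)$ and linearized by $\det E_p$. The scalar automorphisms of $X$ rescale $s$, so $M$ is projective over that moduli space, and hence projective. By Proposition~\ref{prop:ext2} and (D1), it is smooth of dimension $n=2r-\chi(v,v)$.

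\begin{prop}\label{prop:conn}
If $\chi(v,v)\le1$, then $M$ is empty or irreducible.
\end{prop}
\begin{proof}
Let $\mathcal X=(\mathcal F,\mathcal V)$ with framing $\sigma$ be the universal family. For $z=(X,s)\in M$, consider the perfect complex
\[R_z=\Cone\bigl(\RHom(X,\mathcal X)\oplus\OO_M\to\mathcal F_p^{\oplus2}\bigr)[-1],\qquad(\phi,t)\mapsto\phi(s)-t\sigma.\]
It has rank $1-n$. By Proposition~\ref{prop:ext2}, its fibres have cohomology only in degrees $0$ and $1$. So it is a map of vector bundles $P^0\to P^1$. At a point $(X',s')$ the kernel consists of the pairs $(\phi,t)$ with $\phi(s)=ts'$. If $t=0$, then $s$ comes from $\ker\phi$, so $\phi=0$. If $t\ne0$, then $\phi$ is surjective, hence an isomorphism. Thus $P^0\to P^1$ drops rank exactly at $z$. Since $n\ge1$, Porteous' formula shows that $c_n(-R_z)$ is nonzero on the component containing $z$ and vanishes on the others. By Grothendieck--Riemann--Roch, its class in rational cohomology does not depend on $z$. So there is only one component.
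\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}(1)]
An $\alpha$-stable system of type $v$ has no subsystem of the same $\alpha$-slope whose type is a multiple of $\delta$; for $\alpha=0$ we use Lemma~\ref{lem:cliff}. So $G(\alpha;v)$ is smooth of dimension $\beta(v)$ by Proposition~\ref{prop:ext2} and (D1). An $\alpha$-stable system remains stable when $\alpha$ is slightly increased. Hence $G(\alpha;v)$ is the image of an open subset of a space $M$ as above.
\end{proof}

\section{Motives of the moduli spaces}

\subsection{The twisted algebra}
Let $\mathcal M$ be the dimensional completion of $K_0(\mathrm{Var}_{\mathbb C})[\LL^{-1}]$. Define the algebra $\prod_{v\in\mathbb N^3}\mathcal M\,x^v$ by the rule
\[x^v\cdot x^w=\LL^{-\chi(w,v)}x^{v+w}.\]
The generating series of a class of systems is $\sum_v[\mathfrak X(v)]x^v$, where $\mathfrak X(v)$ is the stack of its members of type $v$. In the situation of (D2), the series of extensions is the product of the series of subobjects and the series of quotients, in this order; compare \cite{Jo}.

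For $0\le\mu<\infty$, let $S_\mu$ be the series of $0$-semistable systems of slope $\mu$, with constant term $1$. Let $S$ be the series of all systems with $E$ locally free and $\mu_{\min}(E)\ge0$. Let $T$ be the series of systems with $E$ a torsion sheaf. For $\alpha>0$ and $t\ge0$, let $S^\alpha_t$ be the series of $\alpha$-semistable systems of $\alpha$-slope $t$.

\begin{lem}\label{lem:HN}
We have $S=\prod_\mu S_\mu=\prod_tS^\alpha_t$, with factors in decreasing order of $\mu$ and of $t$.
\end{lem}
\begin{proof}
A semistable bundle of negative slope has no sections. So $\mu_{\min}(E)\ge0$ holds if and only if all $\alpha$-Harder--Narasimhan factors of $X$ have non-negative $\alpha$-slope. Now apply (D2) to the two Harder--Narasimhan stratifications. The required groups $\Ext^2$ vanish by Proposition~\ref{prop:ext2}.
\end{proof}

Let $\bar S$ and $\bar T$ be the parts of $S$ and $T$ with $k=0$, and put
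\[U=\sum_{n\ge0}\frac{x^{(n,0,n)}}{[\mathrm{GL}_n]}.\]
The series $\bar S$, $\bar T$ and $T$ are known in terms of $Z(t)=\sum_n[\Sym^nC]t^n$. Indeed, the stack of bundles of rank $r$ and any given degree has class
\[\frac{[\operatorname{Jac}C]}{\LL-1}\,\LL^{c(r^2-1)}\prod_{i=2}^rZ(\LL^{-i})\]
by \cite{BD}, and this determines $\bar S$ by the Harder--Narasimhan recursion. The classes $\tau_d$ of the stacks of torsion sheaves of degree $d$ satisfy $\sum_d\tau_dt^d=\prod_{i\ge1}Z(\LL^{-i}t)$, and $T=\sum_{d,k}\tau_d[\Gr(k,d)]x^{(0,d,k)}$.

\subsection{A functional equation}
For $r\le k$ put $(r,d,k)^\dagger=(k-r,d,k)$. Extend $\dagger$ linearly to series supported on such types.

\begin{thm}\label{thm:FE}
The series $S\bar S^{-1}U^{-1}$ is supported on types with $r\le k$, and
\begin{equation}\label{eq:FE}
\bigl(S\,\bar S^{-1}U^{-1}\bigr)^\dagger=T\,S\,\bar S^{-1}\,\bar T^{-1}U^{-1}.
\end{equation}
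\end{thm}
\begin{proof}
Let $P$ be the series of systems with $E$ locally free and generically generated by $V$. Let $Q$ be the series of systems with $E$ generated by $V$, where torsion is allowed.

A system counted by $S$ has a unique subsystem counted by $P$ whose quotient is a bundle with the zero space of sections: saturate the image of $V\ts\OO$. By \eqref{eq:ext2}, $\Ext^2(X'',-)=0$ when $k''=0$. Hence $S=P\bar S$. Similarly, $TS$ counts all systems whose torsion free quotient has $\mu_{\min}\ge0$, and taking the image of $V\ts\OO$ gives $TS=Q\bar T\bar S$.

If $V$ generically generates $E$, then every nonzero map $E\to\OO$ is nonzero on $V$. So $X$ has a canonical split quotient $(\OO,H^0(\OO))^{\oplus n}$, with kernel $(E^\circ,V^\circ)$ satisfying $\Hom(E^\circ,\OO)=0$. Thus $P=P^\circ U$ and $Q=Q^\circ U$, where $\circ$ denotes the extra condition $\Hom(E,\OO)=0$.

Finally, $(E,V)\mapsto(N_X^*,V^*)$ identifies the stacks counted by $Q^\circ$ and $P^\circ$. The inverse sends $(F,V^*)$ to the cokernel of $F^*\to V\ts\OO$. Here $V^*\to H^0(F)$ is injective exactly when $\Hom(E,\OO)=0$, and $V\to H^0(E)$ is injective exactly when $\Hom(F,\OO)=0$. Therefore $(P^\circ)^\dagger=Q^\circ$.
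\end{proof}

\subsection{The recursion}\label{sec:rec}
The equation \eqref{eq:FE} does not determine the series $D=\sum_{n\ge0}[\gS(n\delta)]x^{n\delta}$ of extremal systems, but we do not need it. By \eqref{eq:delta}, $D$ is central, and multiplication by $D$ commutes with $\dagger$. So \eqref{eq:FE} still holds when $S_c$ is replaced by $D^{-1}S_c$, and $S$ by $D^{-1}S$.

Make this replacement, and let $s(v)$ be the coefficient of $x^v$ in $S_{d/r}$. Then $s(v)=[\gS(v)]$ if $d\ne cr$ or $k=0$. The values with $k=0$ are known. Given all values in rank less than $r$, we find those in rank $r$ in three steps.
\begin{enumerate}
\item If $d\le cr$ and $k\ge2r$, then $s(v)=0$. This follows from Lemma~\ref{lem:cliff} and the definition of $D$.
\item Let $d\le cr$ and $0<k<2r$. The coefficient of $x^v$ in $S\bar S^{-1}U^{-1}$ is $s(v)$ plus known terms. It vanishes if $k<r$. Otherwise it equals the coefficient of $x^{v^\dagger}$ on the right of \eqref{eq:FE}, which involves only ranks at most $k-r<r$. This determines $s(v)$.
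\item For $d\ne cr$, let $e(r,d,h)$ be the class of the stack of semistable bundles with exactly $h$ sections. Then
\[s(r,d,k)=\sum_{h\ge k}[\Gr(k,h)]\,e(r,d,h),\qquad e(r,d,h)=e(r,2cr-d,h-d+cr).\]
The first relation is unitriangular, and the second is Serre duality. In negative degree only $h=0$ occurs. These relations determine $s(v)$ for $d>cr$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{main1}(2)]
We may assume $d\ge0$. Moving $\alpha$ within its chamber, we may also assume $\mu_\alpha(v)\ne c+2\alpha$. We have computed $D^{-1}S$. By induction on the rank, it has a unique ordered factorization into series with constant term $1$, each supported on a single $\alpha$-slope. By Lemma~\ref{lem:HN}, the factors are the $S^\alpha_t$ for $t\ne c+2\alpha$. This gives $[\gS_\alpha(v)]$. Since $\gcd(r,d,k)=1$, semistable systems are stable and there is a universal family \cite{BGMMN1}. Hence $[G(\alpha;v)]=(\LL-1)[\gS_\alpha(v)]$. All the initial data are polynomials in the classes $[\Sym^iC]$ of the stated form.
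\end{proof}

\section{Non-emptiness in genus four and five}

From now on $g\in\{4,5\}$.

\subsection{Numerical data}
Put $r_0=0$ and
\begin{align*}
g=4:&\quad(r_j,d_j)=(1,0),(3,6),(4,12)\quad(j=1,2,3),&&J=\{1,2\};\\
g=5:&\quad(r_j,d_j)=(j^2,4j(j-1))\quad(j\ge1),&&J=\{1,2,\dots\}.
\end{align*}
Let $k_j=r_{j-1}+r_j$, $\mu_j=d_j/r_j$ and $\gamma_j=(r_j,d_j,k_j)$. Then $\chi(\gamma_j,\gamma_j)=1$, and $j\in J$ if and only if $\mu_j<c$. For $j\in J$ we have
\begin{equation}\label{eq:rec}
d_{j+1}=2cr_j-d_j,\qquad r_{j+1}=cr_j+r_{j-1}-d_j,\qquad d_{j+1}^2=4cr_jr_{j+1}.
\end{equation}
For $j\in J$ define
\[\Lambda_j(v)=r_{j+1}k+r_jl-d_{j+1}r,\qquad\varphi_j(\mu)=\frac{r_j(\mu+c)-d_j}{k_{j+1}}.\]
By \eqref{eq:chi} and \eqref{eq:rec},
\[\Lambda_j(v)=\chi(v,\gamma_j)=\chi(\gamma_{j+1},v)=rk_{j+1}\bigl(\kappa-\varphi_j(\mu)\bigr).\]
For $\mu_j<\mu\le\mu_{j+1}$ and $\mu<c$, the condition $k\le b(r,d)$ of Theorem~\ref{main2} is $\Lambda_j(v)\le0$.

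\begin{lem}\label{lem:lines}
Let $v,v'$ be types of positive rank with slopes in $[0,c]$, and let $j\in J$.
\begin{enumerate}
\item If $\Lambda_j(v)\le0$, then $\kappa\lambda\le c$. Equality holds exactly for the multiples of the $j$-th element $w_j$ of $\mathcal W$.
\item If $i\le j$, $\mu\ge\mu_j$ and $\Lambda_i(v)\le0$, then $\Lambda_j(v)\le0$.
\item If $\Lambda_j(v)\le0$, then $\kappa<1+\mu/c$.
\item If $\Lambda_j(v)\le0$, $\Lambda_j(v')\le0$ and $\mu\ge\mu'\ge\mu_j$, then $\chi(v,v')\le0$. Equality holds only if $v$ and $v'$ are multiples of $w_j$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Use $r_{j+1}k+r_jl\ge2\sqrt{r_jr_{j+1}kl}$ and \eqref{eq:rec}. Equality means $r_{j+1}k=r_jl=d_{j+1}r/2$, and $w_j$ is the primitive solution.

(2) The gradient $r_i/k_{i+1}$ of $\varphi_i$ increases with $i$. Moreover $\varphi_i(\mu_{i+1})<\varphi_{i+1}(\mu_{i+1})$, because $\Lambda_i(\gamma_{i+1})=\Lambda_{i+1}(\gamma_{i+1})=1$ and $k_{i+1}<k_{i+2}$.

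(3) We have $\varphi_j(0)=(r_{j+1}-r_{j-1})/k_{j+1}<1$ and $\varphi_j(c)=d_{j+1}/k_{j+1}<2$.

(4) Put $\bar\lambda=\varphi_j(\mu')-\mu'+c\ge\lambda'$. This is a decreasing function of $\mu'$, and $\Lambda_j(\gamma_j)>0$. So $\bar\lambda<\lambda(\gamma_j)=k_{j+1}/r_j$. By \eqref{eq:chi},
\[\frac{\chi(v,v')}{rr'}\le\varphi_j(\mu)\bar\lambda-c-\mu+\mu'=\bigl(\varphi_j(\mu')\bar\lambda-c\bigr)-(\mu-\mu')\Bigl(1-\frac{r_j\bar\lambda}{k_{j+1}}\Bigr).\]
Now apply the argument of (1) to the first bracket.
\end{proof}

\subsection{The dual span of a general system}

\begin{prop}\label{prop:span}
Let $v=(r,d,k)$ satisfy $r<k$, $0<\mu\le c$ and $\nu:=d/(k-r)>c$. Let $(F,W^*)$ be a general point of a component of $\gS(v^\dagger)$, and let $f:F^*\to W\ts\OO$ be the dual of the evaluation map. Then one of the following holds.
\begin{enumerate}
\item The map $f$ is injective, and $(\coker f,W)$ is a point of $\gS(v)$.
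\item There is a $0$-stable system of a type $v'$ such that
\[\chi(v',v')=1,\qquad\chi(v,v')\ge1,\qquad\max(0,2c-\nu)<\mu'<\mu,\qquad\kappa'\ge1+\mu'/\nu.\]
\end{enumerate}
\end{prop}
\begin{proof}
Put $A=F^*$. The sheaf $\coker f$ has rank at least $r$ and degree at most $d$. Its dual is the kernel bundle of $(F,W^*)$. Let $B$ be a stable quotient bundle of $\coker f$ of minimal slope, let $V'\subset H^0(B)$ be the image of $W$, and let $v'$ be the type of $(B,V')$. If $f$ is injective with semistable locally free cokernel, then (1) holds, because $H^0(A)=0$. Otherwise $\mu'<\mu$, which we now assume.

Lemma~\ref{lem:ker} and the semistability of $F$ give $0<d'\le\nu(k'-r')$, so $\kappa'\ge1+\mu'/\nu$. Proposition~\ref{prop:ext2}(1) gives $\mu'>2c-\nu$. All Harder--Narasimhan slopes of $R=\ker(\coker f\to B)$ are at least $\mu'$. Hence $d'\le d$ and
\[\Ext^1(A,R)=\Hom(R,A\ts K)^*=0.\]

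We count dimensions, keeping $W$ fixed. The pairs $(A,f)$ form a stack of dimension at least $\chi(A,W\ts\OO)-\chi(A,A)$ at every point. As $\mu'<c$, the stack $\gS(v')$ is smooth of dimension $-\chi(v',v')$. So the quotients $W\ts\OO\to B$ of type $v'$ form a family of dimension at most $kk'-\chi(v',v')$. Fix such a quotient, with kernel $P$. Then $f$ factors through a map $A\to P$ with cokernel $R$. By (D4), these maps move in a family of dimension $\chi(A,P)-\chi(A,A)$. Since $(A,f)$ is general, we get $\chi(A,B)\le kk'-\chi(v',v')$. As $\chi(v,v')=kk'-\chi(A,B)$, this says
\begin{equation}\label{eq:persist}
\chi(v,v')\ge\chi(v',v').
\end{equation}

By Theorem~\ref{thm:petri}, $\chi(v',v')\le1$. It remains to exclude $\chi(v',v')\le0$. In that case $0<\lambda'\le c/\kappa'<\nu$. If $r'\le r$, then $\kappa=1+\mu/\nu\le\kappa'+(\mu-\mu')/\nu$ gives
\[\chi(v,v')\le rr'\bigl(\kappa'\lambda'-c-(\mu-\mu')(1-\lambda'/\nu)\bigr)<\frac r{r'}\chi(v',v')\le\chi(v',v').\]
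If $r'>r$, then
\begin{align*}
\chi(v-v',v')&=(r-r')k'-(d-d')r'+l'\bigl((k-r)-(k'-r')\bigr)\\
&\le(r-r')k'-(d-d')(r'-l'/\nu)<0.
\end{align*}
Both contradict \eqref{eq:persist}.
\end{proof}

\subsection{Rigid bundles and the upper bound}

\begin{prop}\label{prop:rigid}
There are semistable bundles $G_j$ of rank $r_j$ and degree $d_j$, with $G_1=\OO$, and exact sequences
\begin{equation}\label{eq:G}
0\to G_{j+1}^*\to\OO^{\oplus k_{j+1}}\to G_j^*\ts K\to0\qquad(j\in J).
\end{equation}
For $j\in J$, the bundle $G_j$ is stable and $h^0(G_j)=k_j$.
\end{prop}
\begin{proof}
Suppose that $G_j$ has been constructed, with $j\in J$. The complete system of $F=G_j^*\ts K$ has type $\gamma_{j+1}^\dagger$, and $\beta(\gamma_{j+1}^\dagger)=0$. So it is an open point of $\gS(\gamma_{j+1}^\dagger)$. Apply Proposition~\ref{prop:span} to it, with $v=\gamma_{j+1}$ and $\nu=2c-\mu_j$.

Suppose that (2) holds there, so that $\mu_j<\mu'<\mu_{j+1}$. Along the line $\kappa=1+\mu/\nu$, the function $\kappa\lambda-c$ is concave in $\mu$. It equals $1$ at $\mu=0$ and is positive at $\mu_{j+1}$. Since $v'$ lies on or above this line,
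\begin{equation}\label{eq:concave}
1/r'^2=\kappa'\lambda'-c>1-\mu'/\mu_{j+1}.
\end{equation}
Let $g=5$. From $k'l'=4r'^2+1$ we get $k'\equiv l'\pmod4$, so $4$ divides $d'$. The fraction $(d'/4)/r'$ lies strictly between $(j-1)/j$ and $j/(j+1)$. So $r'\ge2j+1$, and the right side of \eqref{eq:concave} is at least $1/(jr')$. This is a contradiction. Let $g=4$. Then $\mu_{j+1}=j+1$, and \eqref{eq:concave} gives $r'\le j$. Thus $(r',d')$ is $(1,1)$ or $(2,5)$. But $k'(k'+2)=4$ and $k'(k'+1)=13$ have no integer solutions.

So we obtain a point $X=(G_{j+1},W)$ of $\gS(\gamma_{j+1})$ and the sequence \eqref{eq:G}. Assume that $j+1\in J$. A Jordan--H\"older filtration of $G_{j+1}$ yields a $0$-stable factor $X'=(E',V')$ of $X$ with $\mu'=\mu$ and $\kappa'\ge\kappa$. Then $\chi(v',v)>0$ and $\Ext^2(X',X)=0$, so $X'$ embeds in $X$. The subsheaf $F^*\cap(V'\ts\OO)$ of $F^*$ has rank at least $k'-r'$ and degree at least $-d'$. Its slope is therefore at least $-\mu/(\kappa'-1)\ge-\nu$. As $F$ is stable, $F^*\subset V'\ts\OO$. This forces $V'=W$ and $E'=G_{j+1}$. Thus $G_{j+1}$ is stable. Theorem~\ref{thm:petri} shows that it has no further sections.
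\end{proof}

For $j\in J$, let $\mathbb G_j$ be the complete system of $G_j$.

\begin{prop}\label{prop:upper}
Let $X$ be $0$-stable with $\mu_j<\mu\le\mu_{j+1}$ and $\mu<c$. Then $\Lambda_j(v)\le0$, unless $X\simeq\mathbb G_{j+1}$.
\end{prop}
\begin{proof}
If $E\simeq G_{j+1}$, then $\Lambda_j(v)=1-k_{j+1}(k_{j+1}-k)$, and the claim is clear. Otherwise $\Hom(G_{j+1},E)=0=\Hom(E,G_j)$. Tensoring \eqref{eq:G} with $E$ gives
\[k_{j+1}h^0(E)\le h^0(E\ts G_j^*\ts K)=r_jd-rd_j+crr_j,\]
which is the required inequality.
\end{proof}

\subsection{Bundles of slope $g-1$}

\begin{prop}\label{prop:middle}
\begin{enumerate}
\item Let $g=4$. A stable bundle of slope $3$ and rank $r\ge2$ has at most $3r/2$ sections. The stable extremal bundles are the one or two trigonal line bundles.
\item Let $g=5$. Stable extremal bundles of rank $r$ exist if and only if $r\le2$. They form families of dimension at most $2$.
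\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $L$ be a trigonal line bundle, and tensor $0\to L^{-1}\to\OO^{\oplus2}\to L\to0$ with $E$. Since $\Hom(L,E)=0=\Hom(E,K\ts L^{-1})$, we get $2h^0(E)\le\chi(E\ts L)=3r$.

(2) Let $E$ be stable and extremal of rank $r$, with complete system $X$. By Lemma~\ref{lem:cliff}, $E$ is globally generated. In Lemma~\ref{lem:ker} we get $I=E$, hence $B^*=N_X$. So $N_X^*$ and $N_X\ts K$ are stable and extremal. By \eqref{eq:ext2}, $\dim\Ext^2(X,X)\le1$, and so $\dim\Ext^1(X,X)\le2$.

To bound $r$ we use the operators of \cite{Ei}. The canonical curve $C\subset\mathbb P^4$ is a complete intersection of quadrics $Q_1,Q_2,Q_3$. Put $E_0=E$, $V_i=H^0(E_i)$ and $E_{i+1}=\ker(V_i\ts\OO\to E_i)\ts K$. The composite $V_{i+1}\ts\OO\to E_{i+1}\subset V_i\ts K$ is a $2r\times2r$ matrix $A_i$ of linear forms, which presents $E_i$. The product $A_iA_{i+1}$ vanishes on $C$, so
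\[A_iA_{i+1}=\sum_sQ_s\,t_{i,s},\qquad t_{i,s}:V_{i+2}\to V_i.\]
The $Q_s$ have no linear syzygies, so $t_{i,s}A_{i+2}=A_it_{i+1,s}$. Thus $t_{i,s}$ is induced by a map $E_{i+2}\to E_i$. By stability, the nonzero $t_{i,s}$ with a given $i$ are proportional isomorphisms.

If all $t_{i,s}$ vanished, the five coefficient matrices of the $A_i$ would anticommute on $\bigoplus V_i$, and every product of six of them would be zero. But no nonzero vector of $V_{i+1}$ is killed by $A_i$. So for some $i$ there are a quadric $Q\supset C$ and a linear matrix $A'$ with $A_iA'=Q\cdot\mathrm{id}$ and $A'A_i=Q\cdot\mathrm{id}$. This makes $V_i\oplus V_{i+1}$ a $\mathbb Z/2$-graded module over the Clifford algebra of $Q$; see \cite{BEH}. Since $Q$ has rank at most $5$, a simple graded submodule $V'\oplus V''$ has $\dim V'=\dim V''=n\le4$. The quadric $Q$ is irreducible. The restricted matrix has determinant proportional to $Q^{n/2}$, and corank $n/2$ at smooth points of $Q$. These include the general point of $C$. So $V'$ generates a subsheaf of $E_i$ of rank at most $n/2$. By Lemma~\ref{lem:cliff} and stability, this subsheaf is $E_i$. Hence $r\le2$.

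For $r=1$, the pencils of degree $4$ are extremal. For $r=2$, choose a smooth quadric containing $C$, and view it as the Lagrangian Grassmannian of $\mathbb C^4$. Let $E$ be the restriction of the quotient bundle, so that $\det E=K$. The kernel of $\bigwedge^2\mathbb C^4\to H^0(K)$ is spanned by an indecomposable element. So $\mathbb C^4\subset H^0(E)$, and no line subbundle contains two independent sections from $\mathbb C^4$. Every quotient line bundle therefore has at least three sections, hence degree greater than $4$. Thus $E$ is stable.
\end{proof}

\subsection{Existence of semistable bundles}
Call a type $v$ of positive rank {\it admissible} if $\Lambda_j(v)\le0$ for some $j\in J$ with $\mu_j\le\mu\le c$.

\begin{thm}\label{thm:ss}
If $v$ is admissible, then $\gS(v)$ contains a system with no extremal subsystem.
\end{thm}
\begin{proof}
The last condition matters only for $\mu=c$. It holds whenever $N_X$ has no nonzero subsheaf of slope at least $-c$.

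First let $k\le r$. If $\mu$ is an integer, take a sum of line bundles, each with at most one chosen section. For non-integral $\mu<2$, a stable bundle with $k$ sections exists whenever $k\le r+(d-r)/g$ \cite{BGN,Me1}. This inequality is admissibility if $\mu<1$, and is automatic if $\mu>1$. Larger slopes are reached by twisting with effective divisors.

Now let $k>r$, and argue by induction on $r$. By Lemma~\ref{lem:lines}(3), $k<2r$ and $\nu=d/(k-r)>c$. Let $j$ be the least index with $\Lambda_j(v)\le0$. Then $\mu_j\le\mu$.

\smallskip
{\it Case 1: $j=1$, or $j\ge2$ and $2c-\nu\ge\mu_{j-1}$.}
We first show that $\gS(v^\dagger)$ is non-empty. Note that $\Lambda_1(v)=k-d+c(k-r)$. If $j=1$, every bundle of rank $k-r$ and degree $d$ has $k$ sections, by Riemann--Roch. If $j\ge2$, consider the type
\[u=\bigl(k-r,\ 2c(k-r)-d,\ \Lambda_1(v)\bigr),\]
which is Serre dual to $v^\dagger$. Its slope $2c-\nu$ lies in $[\mu_{j-1},c)$, and \eqref{eq:rec} gives $\Lambda_{j-1}(u)=\Lambda_j(v)\le0$. So $u$ is admissible of smaller rank, and $\gS(v^\dagger)\ne\emptyset$ by induction.

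Apply Proposition~\ref{prop:span}, and suppose that (2) holds there. By Proposition~\ref{prop:upper} and Lemma~\ref{lem:lines}(1), $v'=\gamma_i$ for some $i\in J$. Thus $\Lambda_i(v)\ge1$ and $2c-\nu<\mu_i<\mu$. Lemma~\ref{lem:lines}(2) forces $i<j$, contrary to $2c-\nu\ge\mu_{j-1}$. So (1) holds. The resulting system has $N_X=F^*$, which is semistable of slope $-\nu<-c$.

\smallskip
{\it Case 2: $j\ge2$ and $2c-\nu<\mu_{j-1}$.}
Write $u=v-\gamma_j=t\gamma_j+(0,y,z)$ with rational $t,y,z$. Then $y\ge0$, as $\mu\ge\mu_j$. The hypothesis says $\nu>d_j/r_{j-1}$, that is, $r_{j-1}y>d_jz$. By the choice of $j$,
\[0\le\Lambda_{j-1}(u)=t+k_jz-r_{j-1}y.\]
One checks from the definitions that $d_j-k_j\ge r_j-1$ and $\mu_{j+1}=d_j/(r_j-1)$. Therefore
\[t>\frac{r_{j-1}(d_j-k_j)}{d_j}\,y\ge\frac{r_j-1}{d_j}\,y.\]
So $u$ has positive rank, and its slope $\mu_j+y/(tr_j)$ lies in $[\mu_j,\mu_{j+1})$. In particular $\mu<c$ in this case. The last entry of $u$ is positive, since $\Lambda_{j-1}(u)\ge0$. Also $\Lambda_j(u)=\Lambda_j(v)-1<0$. Thus $u$ is admissible, and by induction there is $X'\in\gS(u)$.

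The sum $X'\oplus\mathbb G_j$ lies in the open stack of systems of type $v$ whose bundle has all Harder--Narasimhan slopes in $[\mu_j,\mu_{j+1})$. By Proposition~\ref{prop:ext2} and (D2), a Harder--Narasimhan stratum of this stack, with factors of types $v_1,\dots,v_m$ in decreasing order of slope, has dimension
\[-\chi(v,v)+\sum_{a<b}\chi(v_a,v_b).\]
By (D1) it suffices to show that the sum is negative for $m\ge2$. Apply Proposition~\ref{prop:upper} and Lemma~\ref{lem:lines}(2) to the Jordan--H\"older factors. We find $\Lambda_j(v_a)\le0$ for $a<m$, and $v_m=n\gamma_j+w$, where $n\ge0$ and $w$ is zero or a type of the same slope as $v_m$ with $\Lambda_j(w)\le0$. Now $\chi(v_a,\gamma_j)=\Lambda_j(v_a)\le0$, and all other contributions to the sum are negative by Lemma~\ref{lem:lines}(4). So the sum is negative unless $m=2$, $w=0$ and $\Lambda_j(v_1)=0$. But then $\Lambda_j(v)=n>0$, a contradiction.
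\end{proof}

\subsection{Existence of stable bundles}

\begin{proof}[Proof of Theorem~\ref{main2}]
By Lemma~\ref{lem:cliff} and Propositions~\ref{prop:upper} and~\ref{prop:middle}, the locus $B(r,d,k)$ is empty unless $v\in\mathcal E$ or $k\le b(r,d)$. The types in $\mathcal E$ occur, by Propositions~\ref{prop:rigid} and~\ref{prop:middle}. Assume from now on that $k\le b(r,d)$. Then $v$ is admissible; for $\mu=c$, take $j=2$ if $g=4$ and $j$ large if $g=5$.

\smallskip
{\it The case $\mu<c$.} Let $\mu_j<\mu\le\mu_{j+1}$, and let $X$ be a general point of a component of $\gS(v)$. By Proposition~\ref{prop:ext2} and (D2), every exact sequence
\begin{equation}\label{eq:JH}
0\to X'\to X\to X''\to0
\end{equation}
of nonzero $0$-semistable systems of slope $\mu$ has $\chi(v',v'')\ge0$. If $\mu=\mu_{j+1}$, then $\chi(\gamma_{j+1},v)\le0$, and $\chi(v,\gamma_{j+1})\le0$ by Lemma~\ref{lem:lines}(2). So neither $X'$ nor $X''$ can be $\mathbb G_{j+1}$.

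Suppose that $E$ is not stable, and choose \eqref{eq:JH} with $X''$ being $0$-stable. Then $\Lambda_j(v'')\le0$ by Proposition~\ref{prop:upper}. We also have $\Lambda_j(v')\le0$. For $\mu<\mu_{j+1}$ this follows from the same proposition. For $\mu=\mu_{j+1}$ it follows from $\Hom(\mathbb G_{j+1},X')=0=\Ext^2(\mathbb G_{j+1},X')$. By Lemma~\ref{lem:lines}(4), $v=mw_j$ with $m\ge2$.

Conversely, let $v=mw_j$ with $m\ge2$. We have just shown that $G(0;w_j)$ is non-empty, so it is a curve. For small $\alpha>0$, the direct sums of $m$ distinct points of this curve form a substack of $\gS_\alpha(v)$ of dimension $0=-\chi(v,v)$. These sums admit framings. By Proposition~\ref{prop:conn}, the framed sums are dense in $M$. A stable bundle with $k$ sections would give a non-empty open subset of $M$ disjoint from them. So $B(r,d,k)=\emptyset$.

\smallskip
{\it The case $\mu=c$.} Having an extremal subsystem is a closed condition on $\gS(v)$, by properness of Quot schemes. Let $X$ be a general point of a component of the complement, which is non-empty by Theorem~\ref{thm:ss}. Suppose that $E$ is not stable, and choose \eqref{eq:JH} with $X''$ being $0$-stable. Then $\Ext^2(X,X')=0$ by Proposition~\ref{prop:ext2}. By (D3), such surjections move in a stack of dimension at most $\dim G(0;v'')-1-\chi(v,v')$. Since $X$ is general, (D1) gives
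\begin{equation}\label{eq:last}
\chi(v,v'')\ge1-\dim G(0;v'').
\end{equation}
If $X''$ is not extremal, \eqref{eq:last} says $k'k''\ge cr'r''$, by Theorem~\ref{main1}(1). This is impossible, because $k'<2r'$ and $k''\le cr''/2$. If $X''$ is extremal, the left side of \eqref{eq:last} is $r''(2k-cr)$. This is at most $0$ for $g=4$, and at most $-2$ for $g=5$. By Proposition~\ref{prop:middle}, the right side is $1$ for $g=4$, and at least $-1$ for $g=5$. Hence $E$ is stable.

\smallskip
Finally, suppose that $v$ is not a multiple of $\delta$. The locus $B(r,d,k)$ is the image of $G(0;v)$, and it is determinantal, so its components have dimension at least $\beta(v)$. By Theorem~\ref{main1}(1), it is irreducible of dimension $\beta(v)$ if non-empty. It is smooth where $h^0=k$, by Theorem~\ref{thm:petri}. At a point of $B(r,d,k+1)$, its tangent space is that of the whole moduli space of stable bundles, so it is singular there.
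\end{proof}

\end{document}
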